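\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ad}{\mathbf{A}_k}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\etBr}{\text{\textup{\'et,Br}}}

\begin{document}
\title[Insufficiency of the \'etale Brauer--Manin obstruction]{Insufficiency of the \'etale Brauer--Manin obstruction: elliptic surfaces with $p_g=q=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any number field $k$, Smeets found a fourfold with trivial Albanese variety which has no rational point, although its \'etale Brauer--Manin set is non-empty. It dominates a surface of general type, and its rational points are not Zariski dense over any number field.

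We show that over any number field the same failure occurs on a surface of Kodaira dimension $1$ with $p_g=q=0$, whose rational points become Zariski dense over a finite extension. The result is unconditional. For varieties with trivial Albanese variety the dimension is the least possible. So is the Kodaira dimension of the surface, unless the standard conjectures on rational or K3 surfaces are false.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$, and let $\Ad$ be the ring of ad\`eles. An adelic point $M=(M_v)$ and a class $\beta\in\Br(X)$ determine an element
$$\langle M,\beta\rangle=\sum_v \mathrm{inv}_v\,\beta(M_v)\in\Q/\Z .$$
The points $M$ for which this vanishes for all $\beta$ form the Brauer--Manin set $X(\Ad)^{\Br}$. The \'etale Brauer--Manin set $X(\Ad)^{\etBr}$ consists of those $M$ which, for each torsor $X'\to X$ under a finite $k$-group, lift to the Brauer--Manin set of some twist of $X'$. Both sets contain $X(k)$.

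Skorobogatov \cite{Sk} introduced the second set to account for a bielliptic surface with $X(k)=\emptyset$ and $X(\Ad)^{\Br}\neq\emptyset$. Poonen \cite{Po} then found threefolds with $X(k)=\emptyset$ and $X(\Ad)^{\etBr}\neq\emptyset$. Surfaces with this property are due to Harpaz and Skorobogatov \cite{HS}, over any number field, and to Colliot-Th\'el\`ene, P\'al and Skorobogatov \cite{CPS}, whose surface is a conic bundle over a real quadratic field. All these varieties map onto a curve of positive genus.

Smeets \cite{Sm} gave the first unconditional examples with trivial Albanese variety. They are fourfolds fibred over a Beauville surface, which has finitely many points over every number field. Simply connected examples follow from Lang's conjectures \cite{SW} or from the $abc$ conjecture \cite{Sm}, and they exist over global function fields \cite{KPS}. Proofs of Vojta's conjecture were announced in December 2026, by Alp\"oge and his collaborators and in \cite{OAI}; we do not use them. In all these constructions with trivial Albanese variety, the source of the failure is a hyperbolicity property, which prevents rational points from being dense over any finite extension.

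We show that no such property is needed. For every number field $k$ and every $m\geq1$ we construct a minimal elliptic \emph{surface} $X$ over $k$, with $q(X)=0$ and $p_g(X)=m-1$, such that $X(k)=\emptyset$, $X(\Ad)^{\etBr}\neq\emptyset$, and $X(L)$ is Zariski dense for some finite extension $L/k$ (Theorem \ref{main}). For $m=1$ it has the Hodge numbers of an Enriques surface.

In \S2 we write down a family of surfaces depending on two constants. In \S3 we choose the constants so that there is no rational point, and in \S4 we prove that there is no obstruction. In \S5 we explain in what sense the result is optimal, and what it leaves open. The appendix contains the Kummer theory that we need.

Several ideas come from earlier work. Double fibres and twists of double covers were used to limit rational points in \cite{CSS1,Sk}. Placing a counterexample to the Hasse principle above the few rational points of a curve is the method of \cite{Po}. Kummer theory was used in \cite{CPS} to control the Brauer group of a conic bundle along all isogenies of the base. The local conditions of Lemma \ref{local} are those of Swinnerton-Dyer's method \cite{CSS2,Wi}. What makes these fit together here is that the singular fibres are fixed first. The whole tower of \'etale covers then produces only finitely many bad places, and one quadratic twist, ramified away from them, removes both the unwanted torsors and the unwanted Brauer classes.

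\paragraph*{More notation and conventions.}
For a finite set $S$ of places containing the archimedean ones, $\OO_S$ is the ring of $S$-integers, and $k(S)\subset k^*/k^{*2}$ is the finite group of classes with even valuation outside $S$. A \emph{prime element} is a generator of a non-zero prime ideal of $\OO_k$; the same letter denotes the corresponding place. If a function $\varphi$ on a smooth curve has even order at a closed point $P$, it has a well-defined value $\varphi(P)\in k(P)^*/k(P)^{*2}$.

We will use the following elementary fact.
\begin{itemize}
\item[(D)] Let $u,u'\in k^*$ be independent modulo squares, and let $\gamma\in k(\sqrt u)$ have norm $\gamma\bar\gamma\in u'k^{*2}$. Then $k(\sqrt\gamma,\sqrt{\bar\gamma})/k$ is dihedral of order $8$, with maximal abelian subextension $k(\sqrt u,\sqrt{u'})$. Its central involution changes the signs of both $\sqrt\gamma$ and $\sqrt{\bar\gamma}$.
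\end{itemize}

\section{An explicit elliptic surface}

We begin with the base curve.

\begin{lemm}\label{base}
There are $d,e\in k$, with $e^2\neq1$ and with $e$ and $d^2-e$ independent in $k^*/k^{*2}$, such that the smooth projective curve
$$C:\quad s^2=f(t),\qquad f(t)=(t^2-d)^2-e,$$
has no rational points other than its two points at infinity.
\end{lemm}

\begin{proof}
The functions $t=y/x$ and $s=x-e/(4x)$ identify $C$ with the elliptic curve $y^2=x(x^2+dx+e/4)$. Start with $d=1$, and with $e$ such that $e$ and $1-e$ are uniformizers at two distinct odd places. This curve has multiplicative reduction at these places, and exactly one rational point of order $2$. Its $2$-division field $k(\sqrt{1-e})$ differs from the $2$-division field $k(\sqrt e)$ of the $2$-isogenous curve. Hence it has no cyclic $4$-isogeny over its $2$-division field \cite[\S4]{Kl}.

By Klagsbrun's theorem \cite[Theorem 1.1]{Kl}, such a curve has infinitely many quadratic twists of rank $0$, provided that the parity of the $2$-Selmer rank is not the same for all twists. Constant parity would imply potentially good reduction everywhere \cite{DD}, so the theorem applies. An elliptic curve has finitely many torsion points of degree at most $2$, so only finitely many twists have a rational torsion point of order greater than $2$. Thus some twist has exactly two rational points.

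Twisting by $\mu$ replaces $(d,e)$ by $(\mu d,\mu^2e)$, which preserves the classes of $e$ and $d^2-e$. A further twist by a square ensures that $e^2\neq1$.
\end{proof}

Take one of the points at infinity as the origin $O$ of $C$, so that $C(k)\cong\Z/2$. By (D), the splitting field $N_0$ of $f$ is dihedral of order $8$, and its central involution fixes no root of $f$.

Fix $m\geq1$. For $\lambda\in k$ put
$$h=t^m+\lambda,\qquad A=eh^2-1,\qquad B=h^2-e,\qquad \Delta=AB(A-B).$$
Note that $A-B=(e-1)(h^2+1)$. We fix $\lambda$ such that
\begin{itemize}
\item[$-$] the polynomial $\Delta$, of degree $6m$, is separable and prime to $f$;
\item[$-$] no point of $C(\bar k)$ above a root of $\Delta$ is a torsion point.
\end{itemize}
Only finitely many $\lambda$ are excluded, because $e^{-1},e,-1$ are distinct and $C$ has finitely many torsion points of degree at most $4m$.

For $a,b\in k^*$, let $V\to\PP^1_k$ be the pencil of curves of genus one in $\PP^3$ given by
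\begin{equation}\label{V}
y^2=bx^2+aA(t)w^2,\qquad z^2=bx^2+aB(t)w^2,
\end{equation}
where $t^mw$ is used instead of $w$ near $t=\infty$. Its fibre at infinity is the smooth curve
\begin{equation}\label{F}
F:\qquad y^2=bx^2+aew^2,\qquad z^2=bx^2+aw^2 .
\end{equation}
The singular fibres lie above the roots of $\Delta$. Each is of type $I_2$: it consists of two conics meeting in two points. The conics lie in the planes
\begin{equation}\label{planes}
y=\pm z\ \text{ if }A=B,\qquad z=\pm\sqrt b\,x\ \text{ if }B=0,\qquad y=\pm\sqrt b\,x\ \text{ if }A=0 .
\end{equation}
At the nodes we have $w\neq0$. Since the roots of $\Delta$ are simple, $V$ is smooth.

The Jacobian of the generic fibre is
$$J:\quad \eta^2=(\zeta-r_1)(\zeta-r_2)(\zeta-r_3),\qquad r_1=0,\quad r_2=-abA,\quad r_3=-abB .$$
Indeed, for $w=1$ and $\zeta=b^2x^2$ we have $(\zeta-r_1,\zeta-r_2,\zeta-r_3)=(b^2x^2,by^2,bz^2)$. So the generic fibre is the $2$-covering of $J$ with class $(1,b,b)$.

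Let $Y=V\times_{\PP^1_k}C$, which is smooth because $f$ is prime to $\Delta$. Let $\iota$ be the involution of $Y$ which changes the signs of $x$, $y$ and $s$, and put $X=Y/\iota$. Writing $x,y$ for the invariant functions $x/s,y/s$, we get the affine equations
\begin{equation}\label{X}
f(t)y^2=bf(t)x^2+aA(t),\qquad z^2=bf(t)x^2+aB(t)
\end{equation}
for the open subset of $X$ where $t\neq\infty$, $f(t)\neq0$ and $w\neq0$.

\begin{prop}\label{geometry}
The double cover $Y\to X$ is \'etale, and $Y\to C$ induces an isomorphism on fundamental groups. The surface $X$ is smooth, projective, geometrically integral and minimal, of Kodaira dimension $1$, with $q(X)=0$ and $p_g(X)=m-1$. For some finite extension $L/k$, the set $X(L)$ is Zariski dense.
\end{prop}

\begin{proof}
A fixed point of $\iota$ would lie above a root of $f$ and satisfy $x=y=0$ or $z=w=0$. This is impossible in (\ref{V}) when $\Delta(t)\neq0$. Hence $Y\to X$ is \'etale, and $X\to\PP^1_k$ is a fibration of genus one with four double fibres.

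The fibration $Y\to C$ is relatively minimal, has no multiple fibres, and has $12m$ singular fibres, all of type $I_2$. Therefore $\chi(\OO_Y)=2m$, and the canonical bundle of $Y$ is the pullback of a line bundle of degree $2m$ on $C$. So $X$ is minimal of Kodaira dimension $1$, and $\chi(\OO_X)=m$.

An elliptic surface with positive Euler number and without multiple fibres has the same fundamental group as its base \cite[Chapter II, Theorem 2.3]{FM}. This gives the assertion on fundamental groups over $\bar k$, hence over $k$. In particular, every regular $1$-form on $Y$ comes from $C$. Since $\iota$ acts on these by $-1$, we get $q(X)=0$, and then $p_g(X)=m-1$.

Finally, $J$ is the pullback under $t\mapsto h$ of a geometrically rational elliptic surface with six fibres of type $I_2$. By the Shioda--Tate formula, that surface has geometric Mordell--Weil rank $8-6=2$. Choose $L$ containing $\sqrt b$ such that $J(L(t))$ and $C(L)$ are infinite. The generic fibre of $V_L$ is then isomorphic to $J$. Hence $Y_L\to C_L$ has infinitely many sections, each with infinitely many $L$-points. So $Y(L)$ and $X(L)$ are dense.
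\end{proof}

\section{Removing the rational points}

Fix a finite set $S$ of places, containing the archimedean and dyadic ones, such that
\begin{itemize}
\item[$-$] the ring $\OO_S$ is principal and contains $d$ and $\lambda$;
\item[$-$] the elements $e$, $e-1$, $d^2-e$ and $\Res(f,A)$ are units of $\OO_S$;
\item[$-$] $S$ contains the set $S_0$ of Proposition \ref{kummer}.
\end{itemize}
The set $S_0$ depends only on $C$, $A$ and $B$. It is essential that $S$ is fixed before $a$ and $b$.

Borrowing a word from \cite{MR}, call a place $v\notin S$ \emph{silent} if $f$ has no root modulo $v$. At such a place, $v(f(t))$ is even for all $t\in k_v$. A place outside $S$ is silent if it is inert in $k(\sqrt e)$, or if its Frobenius is the central involution of $\Gal(N_0/k)$.

For each non-trivial $\tau\in k(S)$, choose by Chebotarev's theorem a place outside $S$ which is inert in both $k(\sqrt\tau)$ and $k(\sqrt e)$. Let $T$ be the finite set of these places. They are silent, and
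\begin{equation}\label{sep}
\text{a class in $k(S)$ which is a square at every $v\in T$ is trivial.}
\end{equation}
Let $c$ generate the product of the primes of $T$ in $\OO_S$.

Write $\Gamma'$ for the closure of the commutator subgroup of $\Gal(\bar k/k)$.

\begin{lemm}\label{prime}
Let $\Sigma\supseteq S$ be a finite set of places, $N/k$ a finite Galois extension, and $\sigma\in\Gamma'$. There is a prime element $\pi\notin\Sigma$, unramified in $N$ with Frobenius conjugate to $\sigma|_N$, such that $\pi$ is a square at each $v\in\Sigma$ and each element of $\OO_\Sigma^*$ is a square at $\pi$.
\end{lemm}

\begin{proof}
Consider $k(\sqrt{\OO_\Sigma^*})$ and the ray class field for a modulus divisible by the real places and by high powers of the finite places of $\Sigma$. These are finite abelian extensions, so $\sigma$ acts trivially on them. Apply Chebotarev's theorem to their compositum with $N$.
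\end{proof}

Apply the lemma with $\Sigma=S\cup T$, $N=N_0$, and $\sigma$ inducing the central involution. We let $b$ be the resulting prime element. It is silent, it is a square at all places of $S\cup T$, and $c$ and $e$ are squares at $b$.

The constant $a$ will be $c$ times one more prime element. The argument is a variant of the classical one of Lind and Reichardt, with a dihedral Frobenius condition as in R\'edei's work.

\begin{prop}\label{fibre}
There is a silent prime element $p\notin S\cup T\cup\{b\}$ such that, for $a=cp$, the curve $F$ satisfies $F(\Ad)\neq\emptyset$ and $F(k)=\emptyset$.
\end{prop}

\begin{proof}
Let $F_0$ be the curve (\ref{F}) with $a=c$. It has the point $(x:y:z:w)=(1:\sqrt b:\sqrt b:0)$ at the places of $S\cup T$, and the point $(0:\sqrt{ce}:\sqrt c:1)$ at $b$. Elsewhere it has good reduction, hence a local point. By the Hasse--Minkowski theorem, its image, the conic
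$$y^2-ez^2=b(1-e)x^2,$$
has a rational point. Parametrize this conic by binary quadratic forms $x,y,z$ in $u=(u_0,u_1)$, and put $g_1=y+z$ and $g_2=c(y-z)/(e-1)$. For $a=cp$, the curve $F$ is the double cover
$$p\,\omega^2=g_1(u)g_2(u),\qquad \omega=cw .$$

The forms $g_1,g_2$ have no common zero. The two zeros of each satisfy $z^2=bx^2$, so they are conjugate over $k(\sqrt b)$. Write $g_i=\kappa_i(u_1-\rho_iu_0)(u_1-\bar\rho_iu_0)$.

The binary quadratic form $(\mu,\nu)\mapsto\mathrm{disc}(\mu g_1+\nu g_2)$ has discriminant $16\,\Res(g_1,g_2)$. Its zeros correspond to the tangents to the conic through $(1:0:0)$, which are the lines $y=\pm\sqrt e\,z$. Hence $\Res(g_1,g_2)\in ek^{*2}$. It follows that the elements
$$\gamma_1=g_2(1,\rho_1),\qquad\gamma_2=g_1(1,\rho_2)$$
of $k(\sqrt b)$ have norms in $ek^{*2}$. By (D) they define dihedral extensions $N_1$ and $N_2$, both with maximal abelian subextension $k(\sqrt b,\sqrt e)$.

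For $i=0,1,2$, restriction maps $\Gamma'$ onto the centre of $\Gal(N_i/k)$, and so defines a non-trivial character $\psi_i:\Gamma'\to\{\pm1\}$. We have $\psi_1=\psi_2$: either one is non-trivial on the commutator of two elements exactly when they generate $\Gal(k(\sqrt b,\sqrt e)/k)$. A group is not the union of two proper subgroups, so some $\sigma\in\Gamma'$ induces the central involution on all three fields.

Choose $\Sigma\supseteq S\cup T\cup\{b\}$ such that the $g_i$ have coefficients in $\OO_\Sigma$, and such that $\kappa_i$, $\mathrm{disc}\,g_i$ and $\Res(g_1,g_2)$ lie in $\OO_\Sigma^*$. Let $p$ be given by Lemma \ref{prime} for $\Sigma$, $N_0N_1N_2$ and $\sigma$. Then $p$ is silent and splits in $k(\sqrt b)$. Both embeddings $k(\sqrt b)\to k_p$ send $\gamma_1$ and $\gamma_2$ to non-square units.

At $v\in\Sigma$ the curve $F$ is isomorphic to $F_0$. At $p$ the form $g_1$ has a zero. Elsewhere $F$ has good reduction. So $F(\Ad)\neq\emptyset$.

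Suppose that $F$ has a rational point, and take $u_0,u_1$ coprime in the principal ring $\OO_\Sigma$. Then $g_1(u)$ and $g_2(u)$ are non-zero and coprime, and their product is $p\omega^2$. So one of them, say $g_i(u)$, is divisible by $p$. The other, $g_j(u)$, is a unit of $\OO_\Sigma$ times a square, hence a non-zero square modulo $p$. But for one of the two embeddings we have $u\equiv u_0(1,\rho_i)$ modulo $p$. Then $g_j(u)\equiv u_0^2\gamma_i$ is not a square, a contradiction.
\end{proof}

From now on $a=cp$, and $X$ is the corresponding surface.

\begin{prop}\label{nopoints}
We have $X(k)=\emptyset$.
\end{prop}

\begin{proof}
Suppose that $M\in X(k)$, and let $\tau\in k^*/k^{*2}$ be the class of the fibre of $Y\to X$ at $M$. The class of the fibre is locally constant on $X(k_v)$, and $X$ is smooth. So for every place $v$ there is a solution of (\ref{X}) over $k_v$ with $xyz\neq0$ and $f(t)\in\tau k_v^{*2}$.

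We first show that $\tau\in k(S)$. Suppose that $v\notin S$ and that $v(f(t))$ is odd. Then $v$ is not silent, so $a$ and $b$ are units at $v$. Since $f$ is monic of even degree, $t$ is integral and $v(f(t))>0$. Hence $A(t)$ is a unit. By the first equation of (\ref{X}), the elements $f(t)y^2$ and $bf(t)x^2$ differ by a unit. Their valuations are odd, so both are negative. The second equation now shows that $v(z^2)$ is odd, which is absurd.

Next let $v\in T$. As $v$ is inert in $k(\sqrt e)$, the valuation of $B(t)=h(t)^2-e$ is even. Since $v(a)=1$, the element $z^2-bf(t)x^2=aB(t)$ has odd valuation, so it is not a norm from the unramified quadratic extension of $k_v$. But $bf(t)$ has even valuation, so it must be a square. Since $b$ is a square at $v$, so is $\tau$.

By (\ref{sep}), $\tau=1$, and $M$ lifts to $Y(k)$. Both fibres of $Y$ above $C(k)$ are isomorphic to $F$. This contradicts Proposition \ref{fibre}.
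\end{proof}

\section{Examples with potentially dense rational points}

Let $C_n$ be a copy of $C$, mapping to $C$ by multiplication by $n$. Put $K_n=k(C_n)$ and $Y_n=Y\times_CC_n$. The levels $n$ are ordered by divisibility. We only use multiples of the integer $N$ of Proposition \ref{kummer}. We identify $F$ with the fibre of $Y_n$ above $O$. Its Jacobian is
$$E:\quad\eta^2=\zeta(\zeta+abe)(\zeta+ab).$$

Let $Z_n$ be the set of closed points of $C_n$ above the roots of $\Delta$. We say that $P\in Z_n$ has \emph{type $i$} if $r_j(P)=r_l(P)$, where $\{i,j,l\}=\{1,2,3\}$. All three types occur, and they are listed in order in (\ref{planes}). At a point of type $i$, the element $(r_j-r_i)(P)$ is $\pm abA(P)$ or $\pm abB(P)$.

Put $R_i=(r_i,0)\in J[2]$. The Weil pairings with $R_1,R_2,R_3$ identify $H^1(K_n,J[2])$ with the group of triples $\xi=(\xi_1,\xi_2,\xi_3)$ in $K_n^*/K_n^{*2}$ with trivial product. The Kummer class $\delta(R_j)$ has entry $r_j-r_i$ in each position $i\neq j$.

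Let $\mathcal Y$ be the generic fibre of $Y_n\to C_n$. Its class $[\mathcal Y]\in H^1(K_n,J)$ is the image of $(1,b,b)$. The Hochschild--Serre spectral sequence gives a homomorphism
\begin{equation}\label{HS}
\Br(Y_n)\longrightarrow H^1(K_n,\Pic\,\overline{\mathcal Y})=H^1(K_n,J)/\langle[\mathcal Y]\rangle .
\end{equation}
Let $\mathfrak A_n\subseteq H^1(K_n,J)$ be the group of those $\alpha$ whose class is the image of some $\beta\in\Br(Y_n)$ which is constant on $F(k_v)$ for every $v\in T$.

For a closed point $P$ of $C_n$, let $\OO$ be the strict henselization of its local ring, and $K'$ the fraction field of $\OO$. The $K'$-points of $J$ which reduce to the identity component form a divisible group. Hence $J(K')/2=0$ if $P\notin Z_n$. If $P\in Z_n$ has type $i$, then $J(K')/2$ is the component group $\Z/2$; the point $R_i$ maps to zero, while $R_j$ and $R_l$ do not. A class $\alpha\in H^1(K_n,J)$ which dies over $K'$ defines an element of $H^1(k(P),J(K'))$. For $P\in Z_n$ it therefore has a residue
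$$\partial_P\alpha\in H^1(k(P),\Z/2)=k(P)^*/k(P)^{*2}.$$

\begin{lemm}\label{local}
Let $\alpha\in\mathfrak A_n$.
\begin{enumerate}
\item[(i)] The class $\alpha$ dies over $K'$ for every $P$. If $P\in Z_n$, then $\partial_P\alpha\in\{1,b\}$, and $\partial_P\alpha=1$ if $P$ has type $1$.
\end{enumerate}
Suppose moreover that $\alpha$ is the image of $\xi\in H^1(K_n,J[2])$.
\begin{enumerate}
\item[(ii)] The $\xi_i$ have even order outside $Z_n$. If $P\in Z_n$ has type $i$, then $\xi_i$ has even order at $P$, and
$$\xi_i(P)=\partial_P\alpha\cdot(r_j-r_i)(P)^{\varepsilon(P)},$$
where $\varepsilon(P)\in\{0,1\}$ is the common parity of the orders of $\xi_j$ and $\xi_l$ at $P$.
\item[(iii)] For $v\in T$, the triple $\xi(O)$ lies in the Kummer image of $E(k_v)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\beta$ correspond to $\alpha$, and let $Y_\OO$ be the base change of $Y_n$ to $\OO$. It is regular and proper, and it has a section because $\sqrt b\in\OO$.

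(i) The Brauer group of a regular proper relative curve over $\OO$ vanishes \cite[\S3]{Gr}. So $\alpha$ dies over $K'$, and its image in $H^1(k(P),\Pic\,\mathcal Y_{K'})$ comes from $H^1(k(P),\Pic\,Y_\OO)$.

Let $P\in Z_n$. Let $D$ be one of the two geometric components of the fibre, and $\ell/k(P)$ its field of definition. Intersection with $D$ is a homomorphism $\Pic\,Y_\OO\to\Z$, invariant under the Galois group of $\ell$. It takes the values $\pm2$ on the components, so it induces a homomorphism $\Pic\,\mathcal Y_{K'}\to\Z/2$. This is non-zero on the difference of two sections meeting different components. Its restriction to $J(K')$ is therefore the quotient map to $J(K')/2$. Hence the restriction of $\partial_P\alpha$ to $\ell$ comes from $H^1(\ell,\Z)=0$. By (\ref{planes}), $\ell=k(P)$ for type $1$, and $\ell=k(P)(\sqrt b)$ otherwise.

(ii) By (i), the restriction of $\xi$ to $K'$ comes from $J(K')/2$. It is thus trivial if $P\notin Z_n$, and equal to $\delta(R_j)^{\varepsilon(P)}$ if $P$ has type $i$. In the second case, $\xi\cdot\delta(R_j)^{\varepsilon(P)}$ is another lift of $\alpha$, and locally it comes from $H^1(k(P),J[2])$. The residue $\partial_P\alpha$ is its image under the map $J[2]\to\Z/2$ with kernel $\langle R_i\rangle$. That image is its $i$-th entry.

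(iii) The fibration is smooth above $O$, and (\ref{HS}) commutes with specialization there. So $\xi(O)$ and $\beta|_F$ have the same image in $H^1(k,E)/\langle[F]\rangle$. Over $k_v$ we have $F\cong E$. Tate's pairing $E(k_v)\times H^1(k_v,E)\to\Q/\Z$ is perfect, and up to sign it is computed by evaluating Brauer classes on divisors of degree $0$ \cite{Li}. Since $\beta$ is constant on $F(k_v)$, the image of $\xi(O)$ in $H^1(k_v,E)$ vanishes.
\end{proof}

\begin{prop}\label{brauer}
Let $\beta\in\Br(Y_n)$ be constant on $F(k_v)$ for every $v\in T$. Then some odd multiple of $\beta|_F$ comes from $\Br(k)$.
\end{prop}

\begin{proof}
Let $\mathfrak A$ be the direct limit of the torsion groups $\mathfrak A_n$. It suffices to show that its $2$-primary part is generated by $[\mathcal Y]$. Indeed, an odd multiple of $\beta$ then lies in the kernel of (\ref{HS}) at some higher level. By specialization, its restriction to $F$ has trivial class in $H^1(k,\Pic\,\overline F)$, and so comes from $\Br(k)$.

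Take an element of $\mathfrak A$ killed by $2$. At some level $n$ it is represented by a class $\alpha\in\mathfrak A_n$ which lifts to a triple $\xi$. We may multiply $\xi$ by the $\delta(R_j)$ and by $(1,b,b)$.

The values at $O$ of the differences $r_j-r_i$ are $\pm abe$, $\pm ab$ and $\pm ab(e-1)$. Hence, for $v\in T\cup\{p\}$, the valuations modulo $2$ of the triples $\delta(R_1)(O)$, $\delta(R_2)(O)$, $\delta(R_3)(O)$ are
\begin{equation}\label{patterns}
(0,1,1),\qquad(1,0,1),\qquad(1,1,0).
\end{equation}
As $\xi_1\xi_2\xi_3$ is a square, we may assume that all $\xi_i(O)$ have even valuation at $p$.

Let $P\in Z_n$ have type $i$. By Lemma \ref{local}(i), $\partial_P\alpha=b^{\nu}$ with $\nu\in\{0,1\}$, and we may take $\nu=0$ if $i=1$. Lemma \ref{local}(ii) and Proposition \ref{kummer} give
$$b^{\nu}(ab)^{\varepsilon(P)}\,\xi_i(O)\in k(S).$$
The valuation at $p$ shows that $\varepsilon(P)=0$. This holds for every $P\in Z_n$, so the $\xi_i$ have even order everywhere. Taking points of types $1$ and $2$, we also get $\xi_1(O)\in k(S)$ and $\xi_2(O)\in k(S)\cup b\,k(S)$. After multiplying by $(1,b,b)$ if necessary, all three $\xi_i(O)$ lie in $k(S)$.

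For $v\in T$ the group $E(k_v)/2$ has order $\#E(k_v)[2]=4$. By (\ref{patterns}), each non-trivial element of its Kummer image has an entry of odd valuation. Lemma \ref{local}(iii) therefore shows that $\xi(O)$ is trivial at every $v\in T$. By (\ref{sep}) it is trivial. Lemma \ref{square} now shows that $\xi$ dies at level $2n$. Thus $\mathfrak A[2]$ is generated by $[\mathcal Y]$.

It remains to see that $[\mathcal Y]\notin2\mathfrak A_n$ for all $n$. If $P\in Z_n$ has type $2$, then $\partial_P$ is trivial on $2\mathfrak A_n$, whereas $\partial_P[\mathcal Y]=b$ by Lemma \ref{local}(ii). Since $b\notin k(S)$, Proposition \ref{kummer} with $\varphi=u=1$ shows that $b$ is not a square in $k(P)$.
\end{proof}

\begin{prop}\label{adele}
There is a point of $F(\Ad)$ which is orthogonal to $\Br(Y_n)$ for all $n$.
\end{prop}

\begin{proof}
The images of the groups $\Br(Y_n)$ in $\Br(F)$ form a directed family. Let $\mathfrak B$ be their union, and let $\mathfrak B_0\subseteq\mathfrak B$ be the subgroup of classes which are constant on $F(k_v)$ for every $v$. Fix $M\in F(\Ad)$.

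Let $\beta\in\mathfrak B_0$. By Proposition \ref{brauer}, $\langle M,\beta\rangle$ has odd order. Let $D$ be the closed point of degree $2$ on $F$ given by $w=0$, $y=z$. By Riemann--Roch, $D$ is linearly equivalent over $k_v$ to $M_v+M_v'$ for some $M'_v\in F(k_v)$. Global reciprocity gives
$$2\langle M,\beta\rangle=\langle M,\beta\rangle+\langle M',\beta\rangle=\sum_v\mathrm{inv}_v\,\beta(D)=0 .$$
So the character $\langle M,\cdot\rangle$ of $\mathfrak B$ vanishes on $\mathfrak B_0$.

Now consider the map
$$E(\Ad)\longrightarrow\mathrm{Hom}(\mathfrak B,\Q/\Z),\qquad Q\longmapsto\langle M+Q,\cdot\rangle-\langle M,\cdot\rangle .$$
It is continuous. It is a homomorphism, because evaluation of Brauer classes respects linear equivalence. As $E(\Ad)$ is compact, the image is closed, and its annihilator in $\mathfrak B$ is $\mathfrak B_0$. By Pontryagin duality, the image contains $-\langle M,\cdot\rangle$. If $Q$ is a preimage, then $M+Q$ is orthogonal to $\mathfrak B$.
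\end{proof}

We have all the ingredients of the main result.

\begin{theo}\label{main}
Let $k$ be a number field and $m\geq1$ an integer. There is a smooth, projective, geometrically integral surface $X$ over $k$ such that
\begin{itemize}
\item[$-$] $X(k)=\emptyset$ and $X(\Ad)^{\etBr}\neq\emptyset$;
\item[$-$] $X$ is minimal of Kodaira dimension $1$, with trivial Albanese variety and $p_g(X)=m-1$;
\item[$-$] $X(L)$ is Zariski dense for some finite extension $L/k$.
\end{itemize}
\end{theo}

\begin{proof}
By Propositions \ref{geometry} and \ref{nopoints}, it is enough to show that the point $M$ given by Proposition \ref{adele} maps into $X(\Ad)^{\etBr}$.

Let $X'\to X$ be a torsor under a finite $k$-group. By Proposition \ref{geometry}, its pullback to $Y$ comes from a torsor $C'\to C$. Twisting both torsors by the fibre of $C'$ at $O$, we may assume that $C'$ has a rational point above $O$. The component of $C'$ through this point is an elliptic curve mapping to $C$ by an isogeny. So $C_n\to C$ factors through $C'$ for some $n$, and $Y_n\to X$ factors through $X'$. Since $M\in Y_n(\Ad)^{\Br}$, its image lies in $X'(\Ad)^{\Br}$. This is the required lift.
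\end{proof}

\section{Smaller examples and simply connected examples}

The dimension in Theorem \ref{main} cannot be lowered. A curve with trivial Albanese variety is a conic, and so satisfies the Hasse principle.

A surface with $q=0$ and Kodaira dimension less than $1$ is geometrically rational, or birational to a K3 or an Enriques surface. An example of this kind would give, after passing to a twist of the canonical double cover in the last case, a rational or K3 surface with non-empty Brauer--Manin set and no rational point. This would contradict the conjecture of Colliot-Th\'el\`ene and Sansuc on rational surfaces, or that of Skorobogatov on K3 surfaces.

Our surfaces are not simply connected. By Proposition \ref{geometry}, the fundamental group of $X(\mathbf C)$ is $\Z^2\rtimes\{\pm1\}$. We have not been able to find an example with potentially dense rational points and finite fundamental group. Nor have we treated elliptic surfaces with other configurations of multiple fibres, such as $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$.

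\section{Appendix: square classes in the isogeny tower}

This appendix uses only $C$, $A$, $B$ and the objects $C_n$, $K_n$, $Z_n$ of \S4. None of these depends on $a$ or $b$. Since $\Pic^0(C)=C(k)$ is killed by $2$, every divisor of degree $0$ on $C_n$ becomes principal on $C_{2n}$.

\begin{lemm}\label{square}
If $\varphi\in K_n^*$ has even order everywhere, then $\varphi=\varphi(O)$ in $K_{2n}^*/K_{2n}^{*2}$.
\end{lemm}

\begin{proof}
Write $\mathrm{div}\,\varphi=2D$. On $C_{2n}$ the divisor $D$ is principal, so $\varphi$ is a constant times a square. Evaluate at $O$ to find the constant.
\end{proof}

We need the open image theorem of Kummer theory, which goes back to Bashmakov and Ribet; see \cite[Theorems 1 and 2]{Be}, or \cite{LT} for an effective version. In the case of one point on an elliptic curve it reads as follows.
\begin{itemize}
\item[(K)] Let $Q_1\in C(\bar k)$ have infinite order. There is an integer $N\geq1$ such that, whenever $nQ=Q_1$ and $R\in N\cdot C[n]$, some element of $\Gal(\bar k/k)$ fixes all torsion points of $C$ and sends $Q$ to $Q+R$.
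\end{itemize}
If (K) holds for $N$, then it holds for every multiple of $N$.

\begin{prop}\label{kummer}
There are an integer $N\geq1$ and a finite set $S_0$ of places of $k$ with the following property. Let $n$ be a multiple of $N$ and let $P\in Z_n$. Let $\varphi\in K_n^*$ have even order at $P$ and at all points outside $Z_n$. Suppose that
$$\varphi(P)=\theta u\quad\text{in }k(P)^*/k(P)^{*2},$$
where $\theta\in k^*$ and $u$ is a non-zero element of $\{1,\pm A(P),\pm B(P)\}$. Then $\theta\,\varphi(O)\in k(S_0)$.
\end{prop}

\begin{proof}
The finitely many geometric points of $Z_1$ have infinite order. Choose $N$ satisfying (K) for all of them. If $N$ divides $n$, then $N\cdot C[n]=C[n/N]$. So the points of $C_n$ above a given geometric point of $Z_N$ are all conjugate, and $Z_n\to Z_N$ is a bijection.

The pullback of $O$ under multiplication by $2$ is linearly equivalent to $4O$. After doubling $N$, we may therefore assume that each $P'\in Z_N$ has even degree and is linearly equivalent to $(\deg P')\,O$. Choose $\varphi_{P'}\in K_N^*$ with divisor $P'-(\deg P')\,O$ and with $\varphi_{P'}(O)=1$ modulo squares.

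Now choose $S_0$, containing the archimedean places, so large that the following holds for each of the finitely many $P''\in Z_{2N}$. The field $k(P'')$ is unramified over $k$ outside $S_0$, and the non-zero values at $P''$ of $A$, $B$ and all the $\varphi_{P'}$ are units outside $S_0$.

Let $n,P,\varphi,\theta,u$ be as in the statement. Let $I\subseteq Z_N$ be the set of points above which $\varphi$ has odd order. It does not contain the image $P_N$ of $P$. The function $\varphi\prod_{P'\in I}\varphi_{P'}$ has even order everywhere on $C_n$. Replace $n$ by $2n$ and $P$ by the point above it. By Lemma \ref{square}, we may then assume that
$$\varphi=\varphi(O)\prod_{P'\in I}\varphi_{P'}\quad\text{in }K_n^*/K_n^{*2}.$$
Represent $\varphi(O)$ by an element of $k^*$. By the hypothesis, the element
$$\mu=\theta\,\varphi(O)\,u\prod_{P'\in I}\varphi_{P'}(P_N)\in k(P_N)^*$$
has a square root $\omega$ in $k(P)$.

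We claim that $\omega\in k(P_{2N})$, where $P_{2N}\in Z_{2N}$ is the image of $P$. Choose a geometric point $Q$ of $P$. The fields $k(P)$, $k(P_{2N})$ and $k(P_N)$ are then the fields of definition of $Q$, $\frac n{2N}Q$ and $\frac nNQ$. Let $\sigma\in\Gal(\bar k/k)$ fix $\frac n{2N}Q$. Then $\sigma Q-Q$ lies in $C[n/2N]$, so it equals $2R$ for some $R\in C[n/N]$. By (K), there is an element $\rho$ which fixes all torsion points and satisfies $\rho Q=Q+R$. It fixes $\frac nNQ$, hence $\mu$, so $\rho\,\omega=\pm\omega$. Since $\rho^2Q=\sigma Q$, we get $\sigma\omega=\rho^2\omega=\omega$. This proves the claim.

Thus $\mu$ is a square in $k(P_{2N})$. Outside $S_0$, this field is unramified over $k$ and $\mu/(\theta\varphi(O))$ is a unit. Hence $\theta\varphi(O)$ has even valuation outside $S_0$.
\end{proof}

\end{document}
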